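\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\title{Critical cluster volumes for Gaussian free field\\
level sets with long bonds in dimensions \(d\ge3\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the level sets of the discrete Gaussian free field and the
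vacant set of random interlacements on \(\Z^d\), \(d\ge3\), after adding
to the lattice independent bonds of intensity
\(\lambda|x-y|^{-d-\alpha}\), with \(\lambda>0\) arbitrarily small.
For every \(\alpha<d\), we prove that there is no percolation at the
critical level. For \(\alpha=2\), where the bonds are not expected to
change the critical exponents, we prove that the critical volume tail is
at most \(Cn^{-(d-2)/(d+2)}\) for \(d=3,4,5\) and at most
\(n^{-1/2+o(1)}\) for \(d\ge6\). These are the exponents of the exactly
solvable metric-graph loop soup, which are conjectured to be universal.

Both results follow from a bound on finite clusters that holds in every
translation-invariant environment and has the optimal exponent for
every \(\alpha<d\). Its proof uses no correlation inequality and no
mixing. It turns the trifurcation count of Burton and Keane into a
renormalization inequality for the volume tail. The case \(\lambda=0\)
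and the matching lower bounds for the two models remain open.
\end{abstract}

\tableofcontents

\section{Introduction}

Critical exponents are believed to be universal. For percolation with
long-range dependence, they should be governed by the dimension and
by the large-scale correlations, and not by the local rules of the
model~\cite{Wei84}. Exactly solvable models are valuable largely because
their exponents should be shared by models that cannot be solved.

For correlations decaying like the Green function of \(\Z^d\), \(d\ge3\),
the solvable model is the critical loop soup on the metric graph, whose
clusters are the sign clusters of the metric-graph Gaussian free field
(GFF)~\cite{Lup16}. Its percolation function vanishes
linearly~\cite{DPR23}, and the critical cluster of the origin satisfies
\begin{equation}\label{eq:cable}
 \Pp(|\cC(0)|\ge n)\asymp
 \begin{cases}
  n^{-\frac{d-2}{d+2}},& d=3,4,5,\\
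  n^{-\frac12},& d>6;
 \end{cases}
\end{equation}
see~\cite{CD24,DPR24} and~\cite{CD25}, respectively.
Gao~\cite{Gao26} recently found the logarithmic correction to the
one-arm probability at \(d=6\), and showed that a box of radius \(r\)
then contains macroscopic clusters of volume
\(r^4(\log r)^{-1/2}\). These results rest on exact formulas for the
two-point function and the cluster capacity.

The two main non-solvable models with the same correlations are the
level sets of the discrete GFF~\cite{BLM87,RS13} and the vacant set of
random interlacements~\cite{Szn10}. They are predicted to have the
metric-graph exponents~\cite{DPR23,CDPR24}. Their phase transitions are
sharp~\cite{DGRS23,DGRST23}, but to our knowledge it is open in low
dimensions whether they percolate at criticality. For Bernoulli
percolation this question was settled in 2026 through the reduction of
Kozma and Nitzan~\cite{KN24}, and a power-law bound with a non-optimal
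exponent followed; see~\cite{Fen26} and the references therein. Those
arguments use the simple law of the configuration outside an explored
cluster. For the GFF, exploring a cluster biases the field around it at
every scale.

In this paper, we keep the law of the open sites unchanged, and add to
the lattice an arbitrarily sparse family of independent long bonds, with
intensity \(\lambda|x-y|^{-d-\alpha}\). By Sak's criterion~\cite{Sak73},
such bonds should not change the exponents if \(\alpha\ge2-\eta\), where
\(\eta\) is the anomalous dimension of the model without them. The
predicted value here is \(\eta=0\). We prove that the transition is
continuous for all \(\alpha<d\). For \(\alpha=2\), we prove the upper
bound in~\eqref{eq:cable}, up to a constant for \(d=3,4,5\) and up to a
subpolynomial factor for \(d\ge6\). In dimension three this gives the
bound \(Cn^{-1/5}\). We are not aware of an earlier bound with the
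conjectured exponent for a non-solvable model with these correlations
below six dimensions.

\paragraph{Notation.}
We write \(|x|\) for the \(\ell^\infty\)-norm, \(|A|\) for the
cardinality of a set, and \(B_r=\{x\in\Z^d:|x|\le r\}\). Constants
\(c,C\), and those implicit in \(\lesssim\), are positive and finite.
They depend only on \(d,\alpha,\lambda\), and in
Section~\ref{sec:models} also on the choice between the two models.
For \(0<\alpha<d\), we set
\[
 \kappa=\frac{d-\alpha}{d+\alpha}.
\]
Thus \(\kappa<\frac12\) if and only if \(d<3\alpha\).

\subsection{Main results}

Fix \(\lambda>0\) and \(0<\alpha<d\). Between each pair of distinct
vertices \(x,y\in\Z^d\), place an independent Poisson number of
\emph{bonds} with mean \(\lambda|x-y|^{-d-\alpha}\). Let \(\mathbb G\)
be the graph formed by the bonds and the nearest-neighbor edges.
Independently of \(\mathbb G\), let the set of open sites be either
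\begin{equation}\label{eq:models}
 \cO_h=\{x:\phi_x\ge h\}\quad(h\in\mathbb R)
 \qquad\text{or}\qquad
 \cO_h=\mathcal V^h\quad(h\ge0),
\end{equation}
where \(\phi\) is the discrete GFF and \(\mathcal V^h\) is the vacant set
of random interlacements at level \(h\). Let \(\cC(x)\) be the cluster of
\(x\) in the subgraph of \(\mathbb G\) induced by \(\cO_h\); it is empty
if \(x\) is closed. Write \(\Pp_h\) for the corresponding law, and set
\[
 \theta(h)=\Pp_h(|\cC(0)|=\infty),\qquad h_*=\inf\{h:\theta(h)=0\}.
\]

\begin{theorem}\label{thm:main}
Let \(d\ge3\), \(\lambda>0\) and \(0<\alpha<d\). In both
models~\eqref{eq:models}, \(h_*\) is finite, \(\theta\) is continuous,
and \(\theta(h_*)=0\). If \(\alpha=2\), then for all \(n\ge16\),
\begin{equation}\label{eq:main-volume}
 \Pp_{h_*}(|\cC(0)|\ge n)\lesssim
 \begin{cases}
  n^{-\frac{d-2}{d+2}},& d=3,4,5,\\
  n^{-\frac12}\exp\bigl(C\sqrt{\log n\log\log n}\,\bigr),& d\ge6,
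 \end{cases}
\end{equation}
and, as \(\varepsilon\downarrow0\),
\begin{equation}\label{eq:main-theta}
 \theta(h_*-\varepsilon)\lesssim
 \begin{cases}
  \varepsilon^{\frac{2(d-2)}{d+2}},& d=3,4,5,\\
  \varepsilon^{1-o(1)},& d\ge6.
 \end{cases}
\end{equation}
\end{theorem}

It follows that, for \(d\le6\), critical clusters have dimension at most
\((d+2)/2\), the dimension of the metric-graph clusters.

\begin{corollary}\label{cor:large}
Let \(\alpha=2\) and \(h=h_*\). For \(d=3,4,5\), \(r\ge1\) and \(a>0\),
the expected number of clusters with at least \(ar^{(d+2)/2}\) vertices
in \(B_r\) is at most \(Ca^{-2d/(d+2)}\). For \(d=6\) and any
\(\varepsilon>0\), the probability that some cluster has at least
\(r^{4+\varepsilon}\) vertices in \(B_r\) tends to zero as
\(r\to\infty\).
\end{corollary}

The volume bound needs no information on the open sites beyond
stationarity. An \emph{environment} is a random graph \(\omega_0\) with
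vertex set \(\cO\subset\Z^d\) whose law is translation invariant. Let
\(\omega\) be obtained by adding to \(\omega_0\) all bonds with both
endpoints in \(\cO\), the bonds being independent of \(\omega_0\).
Define the clusters \(\cC(x)\) in \(\omega\), and set
\[
 \pi(n)=\Pp(n\le|\cC(0)|<\infty),\qquad n>0.
\]

\begin{theorem}\label{thm:general}
Let \(d\ge1\), \(\lambda>0\) and \(0<\alpha<d\). There is
\(C=C(d,\alpha,\lambda)\) such that, for every environment and every
\(n\ge16\),
\[
 \pi(n)\le
 \begin{cases}
  Cn^{-\frac{d-\alpha}{d+\alpha}},& d<3\alpha,\\
  n^{-\frac12}\exp\bigl(C\sqrt{\log n\log\log n}\,\bigr),& d\ge3\alpha.
 \end{cases}
\]
\end{theorem}

Theorem~\ref{thm:general} makes no assumption of criticality, and
infinite clusters may be present. Its exponent is optimal for every
\(\alpha\); see Remark~\ref{rem:optimal}. At \(\alpha=2\), the two
regimes meet in dimension six.

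We recall the closest earlier work, which concerns long-range Bernoulli
percolation, where all sites are open. Berger~\cite{Ber02} proved that
there is no critical percolation for \(\alpha<d\); see~\cite{Mon24} for
inhomogeneous models. Hutchcroft bounded the critical volume tail by
\(Cn^{-(d-\alpha)/(2d+\alpha)}\)~\cite{Hut21} and later by
\(Cn^{-(d-\alpha)/(2d)}\)~\cite{Hut22}. The value
\(\kappa\wedge\frac12\) is the one predicted for that model when long
bonds dominate. It was established in~\cite{Hut25} in a range that
includes \(\alpha<1\), together with lower bounds and logarithmic
corrections; see also~\cite{BB24}. The proofs of these sharp results use
the van den Berg--Kesten inequality and the homogeneity of the model,
which a correlated environment does not provide.

We also state what is not proved here. Our constants diverge as
\(\lambda\downarrow0\), so the nearest-neighbor models are not covered.
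We do not prove lower bounds matching~\eqref{eq:main-volume}, and we do
not identify the correction in dimension six. Finally, the predicted
exponent in~\eqref{eq:main-theta} is \(1\) in all dimensions, which we
reach only for \(d\ge6\).

\subsection{Proof strategy}

The main work is the proof of Theorem~\ref{thm:general}. Define the
truncated half moment
\begin{equation}\label{eq:S}
 S(m)=\E\bigl[(|\cC(0)|\wedge m)^{1/2};\,|\cC(0)|<\infty\bigr]
     =\int_0^m\frac{\pi(u)}{2\sqrt u}\,du .
\end{equation}

\medskip\noindent\textbf{The renormalization inequality.}
We show that, for all \(n\ge1\) and all large \(K\),
\begin{equation}\label{eq:strategy}
 \pi(n)\le4\pi(Kn)+CK^2n^{-\kappa}+Cn^{-1/2}S(n/K).
\end{equation}
Suppose that \(\pi(n)\) behaved like \(n^{-b}\) with \(0<b<\frac12\).
Then the first and third terms on the right would be of order
\(K^{-b}\pi(n)\) and \(K^{b-1/2}\pi(n)\). Both are negligible for large
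\(K\), so \(b\ge\kappa\).

\medskip\noindent\textbf{Counting trifurcations.}
To prove~\eqref{eq:strategy}, we mark vertices at rate \(t=1/n\), using
the ghost field of Aizenman and Barsky~\cite{AB87}. Let \(M\) be the
density of the finite marked clusters. We tile \(\Z^d\) by cubes and
set aside some of the bonds inside each cube. This breaks the clusters
into \emph{pieces}. Inside a cube, the bonds set aside join all pairs of
open sites at the same rate, whatever the geometry of the environment.

Suppose that a piece \(P\) is joined to the surrounding marked clusters
at total rate \(v\le1\), and that no single cluster accounts for much of
this rate. Then \(P\) is joined to one of them with probability about
\(v\), and to three of them with probability about \(v^3\). In the
second case \(P\) is a trifurcation. As in the argument of Burton and
Keane~\cite{BK89}, a cluster has fewer trifurcations than marks. Hence,
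per unit volume,
\[
 \sum_Pv_P^3\lesssim tM .
\]
By H\"older's inequality, these pieces contribute at most
\[
 \sum_P|P|v_P\lesssim(tM)^{1/3}\Bigl(\sum_P|P|^{3/2}\Bigr)^{2/3}
\]
to \(M\). This produces the last term of~\eqref{eq:strategy}. A single
cluster can dominate the rate only if it is very large or if the marked
clusters are locally sparse. These two cases produce the other terms.

\medskip\noindent\textbf{The two models.}
Since Theorem~\ref{thm:general} is uniform in the level, \(\theta\) is a
uniform limit of continuous functions. The
bound~\eqref{eq:main-theta} then follows from the entropy method of
Dewan and Muirhead~\cite{DM23}, applied to cluster volumes as
in~\cite{Hut22b}.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:prelim} contains the preliminaries.
Section~\ref{sec:renorm} proves the renormalization inequality, and
Section~\ref{sec:volume} deduces Theorem~\ref{thm:general}.
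Section~\ref{sec:models} proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:large}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian free field and random interlacements}
\label{sec:fields}

The facts in this subsection are used only in
Section~\ref{sec:models}. For \(d\ge3\), let \(G\) be the Green function
of simple random walk. The GFF \(\phi\) is the centered Gaussian field
with covariance \(G\). Random interlacements at level \(u\) form a
Poisson process of trajectories with intensity \(u\nu\), where the
trajectories visiting a given vertex have \(\nu\)-measure
\(1/G(0,0)\le1\)~\cite{Szn10}. The vacant set \(\mathcal V^u\) consists of
the unvisited vertices. In the usual coupling of all levels, each vertex
leaves \(\mathcal V^u\) at an exponentially distributed level.

For nearest-neighbor connections, \(\{\phi\ge h\}\) percolates when
\(h<0\)~\cite{BLM87}, and \(\mathcal V^u\) percolates when \(u\) is
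small~\cite{SS09}. By Sznitman's isomorphism theorem~\cite{Szn12}, the
interlacement occupation field \(\ell^u\) can be coupled with two GFFs
\(\phi,\phi'\) so that
\(\ell^u_x+\frac12\phi_x^2=\frac12(\phi'_x+\sqrt{2u})^2\) for all \(x\).
Since \(\ell^u\) vanishes on \(\mathcal V^u\), in this coupling
\begin{equation}\label{eq:iso}
 \mathcal V^u\subset\bigl\{x:|\phi_x|\vee|\phi'_x|\ge\sqrt{u/2}\bigr\}.
\end{equation}

\subsection{Mass transport and branch counts}

Consider a random family of disjoint finite subsets of \(\Z^d\) and a
random function \(f:\Z^d\to[0,\infty)\), whose joint law is translation
invariant. Let \(W\) be the union of the sets, and let \(A(x)\) be the
set containing \(x\in W\). The mass-transport principle gives
\begin{equation}\label{eq:mtp}
 \E[f(0);\,0\in W]
 =\E\Bigl[\frac1{|A(0)|}\sum_{x\in A(0)}f(x);\,0\in W\Bigr].
\end{equation}
Indeed, translating by \(-x\) turns the term indexed by \(x\) on the
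right into \(\E[f(0)|A(0)|^{-1};\,0\in W,\,-x\in A(0)]\), and these terms
sum to the left-hand side.

The next lemma is a form of the Burton--Keane count~\cite{BK89}.

\begin{lemma}\label{lem:tree}
Let \(H\) be a finite connected graph with \(k\) marked vertices. For a
vertex \(z\), let \(D_z\) be the number of components of
\(H\setminus\{z\}\) that contain a marked vertex. Then
\(\sum_z(D_z-2)_+\le k\mathbf 1_{\{k\ge3\}}\).
\end{lemma}

\begin{proof}
If \(k\le2\), every term vanishes. Otherwise, let \(T\) be a minimal tree
in \(H\) containing the marked vertices. All its leaves are marked. If
\(D_z\ge2\), then \(T\) contains \(z\), together with an edge from \(z\)
into each of the \(D_z\) components. Hence \(\deg_Tz\ge D_z\). In a tree
with at least one edge, \(\sum_z(\deg_Tz-2)_+\) equals the number of
leaves minus two.
\end{proof}

\begin{lemma}\label{lem:branches}
Let \(L\ge6\), and let \(w_1,\dots,w_j\ge0\) have sum \(v>0\) and satisfy
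\(w_i\le v/L\) for all \(i\). If \(D\) is a sum of independent Bernoulli
variables with parameters \(1-e^{-w_i}\), then
\[
 \E(D-2)_+\ge c\min\{v^3,v,L\},
\]
where \(c>0\) is an absolute constant.
\end{lemma}

\begin{proof}
For each integer \(1\le k\le L/2\), there are \(k\) disjoint groups of
indices, each of weight at least \(v/(2k)\). To form a group, add indices
until its weight first reaches \(v/(2k)\). Its weight is then at most
\(v/(2k)+v/L\le v/k\), so this can be done \(k\) times.

With \(k=3\), we obtain
\(\E(D-2)_+\ge(1-e^{-v/6})^3\ge c(v\wedge1)^3\). This proves the lemma
when \(v\wedge L\le24\). Otherwise take
\(k=\lfloor(v\wedge L)/2\rfloor\ge12\). Each group has weight at least
one, so \(\E(D-2)_+\ge k/2-2\ge k/3\).
\end{proof}

\section{The renormalization inequality}\label{sec:renorm}

Throughout this section and the next, the environment is arbitrary.
For \(t>0\), give each vertex \(x\) an independent Poisson number
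\(\sigma_x\) of marks with mean \(t\). We call a cluster \emph{green} if
it is finite and contains a mark. Set
\[
 M=M(t)=\Pp(\cC(0)\text{ is green})
  =\E\bigl[1-e^{-t|\cC(0)|};\,|\cC(0)|<\infty\bigr].
\]

\begin{proposition}\label{prop:renorm}
There is \(C_0\ge1\) such that, whenever \(t,m>0\), \(tm\le1\) and
\(N\ge1\vee6m\),
\begin{equation}\label{eq:renorm}
 M\le\pi(N)+C_0\frac Nm\,N^{-\kappa}+C_0\,tmM
        +C_0(tM)^{1/3}S(m)^{2/3}.
\end{equation}
\end{proposition}

\subsection{Cube bonds and pieces}

Fix \(t,m,N\) as in Proposition~\ref{prop:renorm}. If
\(\lambda N^2<1\), the second term on the right of~\eqref{eq:renorm}
exceeds one for large \(C_0\). We therefore assume \(\lambda N^2\ge1\),
and set
\[
 L=N/m,\qquad r=\bigl\lfloor(\lambda N^2)^{1/(d+\alpha)}\bigr\rfloor,
 \qquad s=\lambda r^{-d-\alpha}.
\]
With these choices,
\begin{equation}\label{eq:scales}
 L\ge6,\qquad sN^2\ge1,\qquad
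 Nr^{-d}\lesssim N^{1-\frac{2d}{d+\alpha}}=N^{-\kappa}.
\end{equation}

Tile \(\Z^d\) by cubes of \(r^d\) vertices, shifted by an independent
uniform element of \(\{0,\dots,r-1\}^d\). Write \(Q(x)\) for the cube
containing \(x\). If \(x\ne y\) lie in the same cube, the number of bonds
between them has mean at least \(s\). We write it as the sum of two
independent Poisson variables, the first of which has mean exactly
\(s\). The bonds counted by the first variable are the \emph{cube
bonds}. The joint law of the environment, the tiling, the two kinds of
bonds and the marks is translation invariant.

A \emph{piece} is a cluster of the graph obtained from \(\omega\) by
deleting the cube bonds. Write \(P(x)\) for the piece containing
\(x\in\cO\). For a finite piece \(P\), let \(\omega\setminus P\) be the
graph obtained from \(\omega\) by deleting the vertices of \(P\). For
each cluster \(\cK\) of \(\omega\setminus P\), define
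\[
 w_P(\cK)=s\sum_{x\in P}|\cK\cap Q(x)|.
\]
Only finitely many of these weights are nonzero. Set
\[
 v_P=\sum_{\cK\text{ green},\ |\cK|\le N}w_P(\cK),
 \qquad
 q_P=\exp\Bigl(-\sum_{\cK\text{ infinite}}w_P(\cK)\Bigr).
\]
Let \(D_P\) be the number of green clusters of \(\omega\setminus P\) that
are joined to \(P\) in \(\omega\). We call \(P\) \emph{exposed} if
\begin{equation}\label{eq:exposed}
 |P|\le N\qquad\text{and}\qquad v_P\ge s|P|NL.
\end{equation}
Each term of \(v_P\) is at most \(s|P|N\). Thus, by~\eqref{eq:scales}, an
exposed piece satisfies
\begin{equation}\label{eq:exposed-properties}
 v_P\ge|P|/m,\qquad\text{and each term of }v_P\text{ is at most }v_P/L.
\end{equation}

For the piece \(P=P(0)\) we abbreviate \(v=v_P\), \(q=q_P\) and
\(D=D_P\). Let \(\mathcal X\) be the event that \(0\in\cO\) and \(P(0)\)
is exposed. Let \(\cF\) be generated by the environment, the tiling, all
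bonds other than the cube bonds with an endpoint in \(P\), and the marks
outside \(P\). Then \(P\), \(v\), \(q\) and \(\mathcal X\) are
\(\cF\)-measurable.

The piece \(P\) is determined without looking at any cube bond or mark,
and every edge of \(\omega\) leaving it is a cube bond. Hence the
following holds when \(0\in\cO\) and \(P\) is finite.
\begin{quote}
\((\ast)\)\ Given \(\cF\), the piece \(P\) is joined to each cluster
\(\cK\) of \(\omega\setminus P\) with probability
\(1-e^{-w_P(\cK)}\), and it contains a mark with probability
\(1-e^{-t|P|}\). These events are conditionally independent.
\end{quote}
In particular, \(q=\Pp(|\cC(0)|<\infty\mid\cF)\).

\subsection{The trifurcation bound}

\begin{lemma}\label{lem:trifurcation}
We have
\begin{equation}\label{eq:trifurcation}
 \E\Bigl[\frac{q\min\{v^3,v,L\}}{|P|};\,\mathcal X\Bigr]\lesssim tM.
\end{equation}
\end{lemma}

\begin{proof}
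Let \(\cC\) be a finite cluster of \(\omega\), and let \(\sigma(\cC)\) be
its number of marks. Contract each piece in \(\cC\) to a vertex, which is
marked if the piece contains a mark. Lemma~\ref{lem:tree}, applied to the
contracted graph, gives
\[
 \sum_{x\in\cC}\frac{(D_{P(x)}-2)_+}{|P(x)|}
 \le\sum_{x\in\cC}\sigma_x\mathbf 1_{\{\sigma(\cC)\ge3\}}.
\]
Write \(\mathcal A=\{1\le|\cC(0)|<\infty\}\). Applying~\eqref{eq:mtp} to
the family of finite clusters and to each of the two summands, we obtain
\begin{equation}\label{eq:count}
 \begin{aligned}
 \E\Bigl[\frac{(D-2)_+}{|P|};\,\mathcal A\Bigr]
 &\le\E[\sigma_0;\,\mathcal A,\ \sigma(\cC(0))\ge3]\\
 &=t\,\Pp(\mathcal A,\ \sigma(\cC(0))\ge2)\le tM.
 \end{aligned}
\end{equation}
The equality is the Poisson identity
\(\E[\sigma_0F(\sigma_0)]=t\,\E[F(\sigma_0+1)]\).

By \((\ast)\), the event \(\mathcal A\) and the variable \(D\) are
conditionally independent given \(\cF\). On \(\mathcal X\), the weights
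in the sum defining \(v\) satisfy the hypothesis of
Lemma~\ref{lem:branches}, by~\eqref{eq:exposed-properties}. Therefore
\[
 \E[(D-2)_+\mathbf 1_{\mathcal A}\mid\cF]\ge cq\min\{v^3,v,L\}
 \qquad\text{on }\mathcal X.
\]
Substituting this into~\eqref{eq:count} proves the lemma.
\end{proof}

\subsection{The density of green clusters}

Let \(\cU\) be the union of the green clusters of \(\omega\) with at most
\(N\) vertices. Then
\begin{equation}\label{eq:split}
 M\le\pi(N)+\Pp(0\in\cU,\ \mathcal X^c)+\Pp(0\in\cU,\ \mathcal X).
\end{equation}
We first show that a piece of \(\cU\) which is not exposed lies mostly
in cubes where \(\cU\) is sparse.

\begin{lemma}\label{lem:sparse}
We have \(\Pp(0\in\cU,\ \mathcal X^c)\le8NLr^{-d}\).
\end{lemma}

\begin{proof}
Let \(P\subset\cU\) be a piece that is not exposed, and let \(\cC\) be
its cluster. Since \(|P|\le|\cC|\le N\), we have \(v_P<s|P|NL\). Each
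cluster of \(\omega\) in \(\cU\setminus\cC\) is also a green cluster of
\(\omega\setminus P\) with at most \(N\) vertices. Hence
\[
 s|P|NL>v_P\ge s\sum_{x\in P}\bigl(|\cU\cap Q(x)|-N\bigr).
\]
The average of \(|\cU\cap Q(x)|\) over \(x\in P\) is thus at most
\(2NL\). So at least half of the vertices \(x\in P\) satisfy
\(|\cU\cap Q(x)|\le4NL\). Applying~\eqref{eq:mtp} first to the family of
such pieces and then to the family of cubes, we obtain
\[
 \begin{aligned}
 \Pp(0\in\cU,\ \mathcal X^c)
 &\le2\,\Pp\bigl(0\in\cU,\ |\cU\cap Q(0)|\le4NL\bigr)\\
 &=2r^{-d}\,\E\bigl[|\cU\cap Q(0)|;\,|\cU\cap Q(0)|\le4NL\bigr]
 \le8NLr^{-d}.\qedhere
 \end{aligned}
\]
\end{proof}

\begin{lemma}\label{lem:exposed}
We have
\(\Pp(0\in\cU,\ \mathcal X)\lesssim tmM+(tM)^{1/3}S(m)^{2/3}\).
\end{lemma}

\begin{proof}
If \(0\in\cU\), then \(P=P(0)\) is joined to no infinite cluster of
\(\omega\setminus P\). Moreover, either \(P\) contains a mark, or it is
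joined to a green cluster of \(\omega\setminus P\) with at most \(N\)
vertices. On \(\mathcal X\), we have \(t|P|\le|P|/m\le v\). By
\((\ast)\), it follows that
\begin{equation}\label{eq:first-moment}
 \Pp(0\in\cU,\ \mathcal X)
 \le\E\bigl[q\,(1-e^{-t|P|-v});\,\mathcal X\bigr]
 \le2\,\E[q\,(v\wedge1);\,\mathcal X].
\end{equation}
We split the last expectation according to the size of \(P\).

\smallskip\noindent\textbf{Case 1.} \(|P|>m\).
On \(\mathcal X\), both \(v\) and \(L=N/m\) are at least \(|P|/m>1\).
Hence \(\min\{v^3,v,L\}\ge|P|/m\), and Lemma~\ref{lem:trifurcation} gives
\[
 \E[q;\,\mathcal X,\ |P|>m]\lesssim tmM.
\]

\smallskip\noindent\textbf{Case 2.} \(|P|\le m\).
By H\"older's inequality,
\[
 \E[q\,(v\wedge1);\,\mathcal X,\ |P|\le m]
 \le\E\Bigl[\frac{q\,(v\wedge1)^3}{|P|};\,\mathcal X\Bigr]^{1/3}
    \E\bigl[q\,|P|^{1/2};\,\mathcal X,\ |P|\le m\bigr]^{2/3}.
\]
Since \((v\wedge1)^3\le\min\{v^3,v,L\}\), the first expectation on the
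right is at most \(CtM\) by Lemma~\ref{lem:trifurcation}. The second
equals \(\E[|P|^{1/2};\,\mathcal X,\ |P|\le m,\ |\cC(0)|<\infty]\). This
is at most \(S(m)\), because \(P\subset\cC(0)\).

\smallskip
Adding the two cases in~\eqref{eq:first-moment} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:renorm}]
Insert Lemmas~\ref{lem:sparse} and~\ref{lem:exposed}
into~\eqref{eq:split}. By~\eqref{eq:scales}, we have
\(NLr^{-d}\lesssim(N/m)N^{-\kappa}\), and~\eqref{eq:renorm} follows.
\end{proof}

\section{Volume upper bounds in stationary environments}
\label{sec:volume}

We use Proposition~\ref{prop:renorm} twice. The first application gives
some polynomial decay, and relies on the coefficient of \(\pi(N)\)
in~\eqref{eq:renorm} being exactly one. The second gives the optimal
exponent.

\subsection{A preliminary power law}

\begin{lemma}\label{lem:apriori}
Let \(\gamma=\kappa/9\). Then \(\pi(n)\lesssim n^{-\gamma}\) for all
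\(n>0\).
\end{lemma}

\begin{proof}
For large \(n\), apply Proposition~\ref{prop:renorm} with
\[
 N=n,\qquad t=n^{-1+\kappa/3},\qquad m=n^{1-2\kappa/3}.
\]
Then \(tm=(N/m)N^{-\kappa}=n^{-\kappa/3}\). Using \(M\le1\) and
\(S(m)\le\sqrt m\) on the right of~\eqref{eq:renorm}, we obtain
\(M\le\pi(n)+Cn^{-\gamma}\). On the other hand,
\(M\ge\pi(n/2)-e^{-tn/2}\). Hence
\(\pi(n/2)-\pi(n)\lesssim n^{-\gamma}\). Since \(\pi\) counts only finite
clusters, \(\pi(n)\to0\) as \(n\to\infty\). Summing over dyadic scales
proves the claim for large \(n\). For bounded \(n\), it follows from
\(\pi\le1\).
\end{proof}

\subsection{Closing the renormalization inequality}

\begin{lemma}\label{lem:recursion}
There is \(C_1\ge1\) such that, for all \(n\ge1\) and \(K\ge4C_0\),
\begin{equation}\label{eq:recursion}
 \pi(n)\le4\pi(Kn)+C_1K^2n^{-\kappa}+C_1n^{-1/2}S(n/K).
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:renorm} with \(t=1/n\), \(m=n/K\) and
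\(N=Kn\). The third term on the right of~\eqref{eq:renorm} is at most
\(M/4\). By Young's inequality, the fourth is at most
\(M/4+C\sqrt t\,S(m)\). Therefore
\[
 M\le2\pi(Kn)+2C_0K^2n^{-\kappa}+Cn^{-1/2}S(n/K).
\]
It remains to note that \(\pi(n)\le M/(1-e^{-1})\le2M\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix \(b\) with \(\gamma\le b\le\kappa\) and
\(\varepsilon:=\frac12-b>0\). Set
\[
 K=\max\bigl\{4C_0,\ 16^{1/\gamma},\
            (2C_1/\varepsilon)^{1/\varepsilon}\bigr\}.
\]
We claim that
\begin{equation}\label{eq:claim}
 \pi(n)\le2C_1K^2n^{-b},\qquad n>0.
\end{equation}
For \(\delta>0\), let \(g(n)=n^{-b}+\delta n^{-\gamma}\) and
\(A=\sup_{n>0}\pi(n)/g(n)\). By Lemma~\ref{lem:apriori}, \(A\) is finite.
Since \(\gamma\le b\), we have
\[
 4\pi(Kn)\le4K^{-\gamma}Ag(n)\le\tfrac14Ag(n).
\]
By~\eqref{eq:S}, \(S(m)\le A\sqrt m\,g(m)/(2\varepsilon)\). As
\(g(n/K)\le K^bg(n)\), this gives
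\[
 C_1n^{-1/2}S(n/K)\le\frac{C_1K^{-\varepsilon}}{2\varepsilon}Ag(n)
 \le\tfrac14Ag(n).
\]
Lemma~\ref{lem:recursion} now yields \(\pi(n)/g(n)\le A/2+C_1K^2\) for
\(n\ge1\). The same bound holds for \(n<1\), where \(\pi\le1\le g\).
Thus \(A\le2C_1K^2\), and letting \(\delta\downarrow0\)
proves~\eqref{eq:claim}.

If \(d<3\alpha\), then \(\kappa<\frac12\), and we take \(b=\kappa\). If
\(d\ge3\alpha\), then \(\kappa\ge\frac12\), and for a given \(n\ge16\) we
take
\[
 \varepsilon=\min\Bigl\{\tfrac14,\ \sqrt{\log\log n/\log n}\Bigr\}.
\]
Both \(\log K\lesssim\varepsilon^{-1}\log(1/\varepsilon)\) and
\(\varepsilon\log n\) are then at most \(C\sqrt{\log n\log\log n}\), and
the theorem follows from~\eqref{eq:claim}.
\end{proof}

\begin{remark}[Optimality]\label{rem:optimal}
Let \(n=\ell^d\) with \(\ell\) an integer, and let
\(R=\lceil2n^{2/(d+\alpha)}\rceil\), so that \(R\ge2\ell\). Take for
\(\omega_0\) the nearest-neighbor graph on a uniform shift of
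\(R\Z^d+\{1,\dots,\ell\}^d\). The expected number of bonds from one of
these boxes to the others is at most \(Cn^2R^{-d-\alpha}\le C\). Each box
is therefore a cluster with probability at least \(c\), and
\(\pi(n)\ge cnR^{-d}\ge cn^{-\kappa}\). So for \(d<3\alpha\) the supremum
of \(\pi(n)\) over all environments is of order \(n^{-\kappa}\). For
\(d\ge3\alpha\), the exponent \(\frac12\) cannot be increased, by the
mean-field bound for critical Bernoulli percolation~\cite{AB87}.
\end{remark}

\section{Level sets and the vacant set}\label{sec:models}

We now take \(d\ge3\) and consider the two models~\eqref{eq:models}. The
mean degree \(\Delta\) of \(\mathbb G\) is finite because \(\alpha>0\).
In particular, \(\mathbb G\) is almost surely locally finite.

\subsection{Finiteness of the critical level}

\begin{lemma}\label{lem:finite}
For the GFF, \(0\le h_*<\infty\). For the vacant set,
\(0<h_*<\infty\).
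\end{lemma}

\begin{proof}
The lower bounds follow from the nearest-neighbor results recalled in
Section~\ref{sec:fields}. For the upper bounds, let \(\phi,\phi'\) be two
GFFs, coupled in any way and independent of \(\mathbb G\). By
\eqref{eq:iso}, it suffices to show that
\(\{|\phi|\vee|\phi'|\ge h\}\) does not percolate in \(\mathbb G\) when
\(h\) is large.

Let \(p_j\) be the \(j\)-step kernel of the lazy simple random walk. It
is positive semidefinite, \(G=\frac12\sum_{j\ge0}p_j\), and
\(p_j(0,0)\lesssim(j+1)^{-d/2}\). We may thus write
\(\phi=\sum_{k\ge1}\xi^k\), where the \(\xi^k\) are independent centered
Gaussian fields with covariances \(\frac12\sum_{2^{k-1}\le j+1<2^k}p_j\).
The field \(\xi^k\) has range less than \(2^k\) and variance at most
\(C2^{-k/2}\). If \(|\phi_x|\ge h\), then \(|\xi^k_x|\ge ch2^{-k/8}\) for
some \(k\). Call a dyadic cube of side \(2^k\) \emph{high for \(\phi\)}
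if it contains a vertex \(x\) with \(|\xi^k_x|\ge ch2^{-k/8}\). This has
probability at most
\[
 \rho_k=1\wedge\bigl(2^{dk+1}\exp(-c'h^22^{k/4})\bigr).
\]

Cubes of different sizes are independent. Cubes of one size fall into
\(2^d\) parity classes, within each of which they are independent. By
keeping the largest class of each size, we see that distinct cubes with
sides \(2^{k_i}\) are all high for \(\phi\) with probability at most
\(\prod_i\rho_{k_i}^{1/2^d}\). Decompose \(\phi'\) in the same way, and
call a cube \emph{high} if it is high for \(\phi\) or for \(\phi'\).
Summing over the choice of field for each cube and using the
Cauchy--Schwarz inequality, the cubes are all high with probability at
most \(\prod_ia_{k_i}\), where \(a_k=2\rho_k^{1/2^{d+1}}\).

Suppose that \(\{|\phi|\vee|\phi'|\ge h\}\) contains an infinite
self-avoiding \(\mathbb G\)-path from the origin. Assign to each of its
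vertices a high cube containing it, and erase the loops in the resulting
sequence of cubes. We obtain distinct high cubes
\(Q_0\ni0,Q_1,Q_2,\dots\) and distinct edges of \(\mathbb G\), the
\(i\)-th of which goes from \(Q_{i-1}\) to \(Q_i\). The cube \(Q_i\) is
determined by its size and the endpoint of this edge. Hence the expected
number of such sequences with \(j\) edges is at most
\[
 \Bigl(\Delta\sum_{k\ge1}2^{dk}a_k\Bigr)^j\sum_{k\ge1}a_k.
\]
For large \(h\), this tends to zero as \(j\to\infty\).
\end{proof}

\subsection{Continuity and critical volumes}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except
for~\eqref{eq:main-theta}]
For each \(h\), the nearest-neighbor graph on \(\cO_h\) is an
environment. By Theorem~\ref{thm:general},
\[
 \sup_h\bigl|\Pp_h(|\cC(0)|\ge n)-\theta(h)\bigr|
 =\sup_h\Pp_h(n\le|\cC(0)|<\infty)\longrightarrow0
 \qquad(n\to\infty).
\]
Given \(\mathbb G\), the event \(\{|\cC(0)|\ge n\}\) depends only on the
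finitely many sites within \(\mathbb G\)-distance \(n\) of the origin.
For a fixed \(h\), almost surely none of them changes state exactly at
level \(h\). By dominated convergence, \(\Pp_h(|\cC(0)|\ge n)\) is
continuous in \(h\). Its uniform limit \(\theta\) is therefore
continuous.

By Lemma~\ref{lem:finite}, \(h_*\) is finite. Since \(\theta\) vanishes
on \((h_*,\infty)\), we conclude that \(\theta(h_*)=0\). Thus
\(\Pp_{h_*}(|\cC(0)|\ge n)=\pi(n)\), and~\eqref{eq:main-volume} is the
case \(\alpha=2\) of Theorem~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
The number of clusters with at least \(n\) vertices in \(B_r\) is at most
\(n^{-1}\#\{x\in B_r:|\cC(x)|\ge n\}\). Its expectation is at most
\(|B_r|\pi(n)/n\). For \(d\le5\), this is at most \(Cr^dn^{-2d/(d+2)}\)
by~\eqref{eq:claim}, and we take \(n=ar^{(d+2)/2}\). For \(d=6\), it is
at most \(r^6n^{-3/2+o(1)}\), and we take \(n=r^{4+\varepsilon}\).
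\end{proof}

\subsection{Entropy estimate and the percolation function}

\begin{lemma}\label{lem:entropy}
For all sufficiently small \(\varepsilon>0\) and all integers \(n\ge1\),
\begin{equation}\label{eq:entropy}
 \theta(h_*-\varepsilon)\le2\,\Pp_{h_*}(|\cC(0)|\ge n)
   +C\varepsilon^2\bigl(1+\E_{h_*}[|\cC(0)|\wedge n]\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We explore \(\cC(0)\) as follows. First test whether the origin is open.
Then repeatedly \emph{process} a tested open vertex that has not yet been
processed: reveal its \(\mathbb G\)-edges to untested vertices, and test
those neighbors one at a time. Stop when no such vertex remains or when
\(n\) vertices have been processed. The record of the exploration
determines whether \(|\cC(0)|\ge n\). Exactly \(|\cC(0)|\wedge n\)
vertices are processed, and no pair is examined twice. So the expected
number of tests is at most \(1+\Delta\,\E_h[|\cC(0)|\wedge n]\).

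We compare the laws of the record at the levels \(h_*\) and
\(h_*-\varepsilon\). The revealed edges have the same conditional law at
both levels. Consider the test of a vertex \(x\), and let \(T\) be the
set of previously tested vertices.

For the GFF at level \(h\), we record \(\phi_x-h\). Let \(H_T\) be the
hitting time of \(T\) by a simple random walk \(X\). By the Markov
property of the GFF, given the earlier record, \(\phi_x-h\) is Gaussian
with mean
\[
 \sum_{y\in T}\mathrm P_x(H_T<\infty,\,X_{H_T}=y)\,(\phi_y-h)
   -h\,\mathrm P_x(H_T=\infty).
\]
Its variance is the Green function at \((x,x)\) of the walk killed on
\(T\), which is at least one. For the same earlier record, the means at
the two levels differ by at most \(\varepsilon\). The conditional
relative entropy of the test is thus at most \(\varepsilon^2/2\).

For the vacant set at level \(h\), we record the trajectories that visit
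\(x\) but not \(T\). Given the earlier record, they form a Poisson
process with intensity \(h\nu'\), where \(\nu'\) has mass at most one.
With \(h=h_*-\varepsilon\), the conditional relative entropy is at most
\(h-h_*+h_*\log(h_*/h)\le\varepsilon^2/h\). This is at most
\(C\varepsilon^2\) when \(\varepsilon\le h_*/2\).

By the chain rule, in both models the relative entropy \(\mathrm H\) of
the record at level \(h_*\) with respect to the record at level
\(h_*-\varepsilon\) satisfies
\[
 \mathrm H\le C\varepsilon^2\bigl(1+\E_{h_*}[|\cC(0)|\wedge n]\bigr).
\]
Let \(p\le p'\) be the probabilities of \(\{|\cC(0)|\ge n\}\) at these
two levels. As in~\cite{DM23}, the data-processing inequality gives
\[
 \mathrm H\ge p\log\frac p{p'}+(1-p)\log\frac{1-p}{1-p'}
 =\int_p^{p'}\frac{u-p}{u(1-u)}\,du\ge\frac{(p'-p)^2}{2p'}
 \ge\frac{p'}2-p.
\]
Hence \(\theta(h_*-\varepsilon)\le p'\le2p+2\mathrm H\).
\end{proof}

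\begin{proof}[Proof of~\eqref{eq:main-theta}]
Let \(\gamma\le b\le\kappa\) with \(b<\frac12\). By~\eqref{eq:claim} and
\(\theta(h_*)=0\), there is \(C_b<\infty\) such that
\[
 \Pp_{h_*}(|\cC(0)|\ge n)\le C_bn^{-b},\qquad
 \E_{h_*}[|\cC(0)|\wedge n]\le2C_bn^{1-b}.
\]
Taking \(n=\lceil\varepsilon^{-2}\rceil\) in~\eqref{eq:entropy}, we
obtain \(\theta(h_*-\varepsilon)\le C_b'\varepsilon^{2b}\). Now let
\(\alpha=2\). For \(d=3,4,5\) we may take \(b=(d-2)/(d+2)\), and for
\(d\ge6\) we may take \(b\) arbitrarily close to \(\frac12\). This
proves~\eqref{eq:main-theta} and completes the proof of
Theorem~\ref{thm:main}.
\end{proof}

\begingroup\small
\begin{thebibliography}{DGRST23}

\bibitem[AB87]{AB87} M.~Aizenman and D.~J. Barsky.
Sharpness of the phase transition in percolation models.
\emph{Comm. Math. Phys.} 108, 1987.

\bibitem[BB24]{BB24} J.~B\"aumler and N.~Berger.
Isoperimetric lower bounds for critical exponents for long-range
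percolation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60, 2024.

\bibitem[Ber02]{Ber02} N.~Berger.
Transience, recurrence and critical behavior for long-range percolation.
\emph{Comm. Math. Phys.} 226, 2002.

\bibitem[BK89]{BK89} R.~M. Burton and M.~Keane.
Density and uniqueness in percolation.
\emph{Comm. Math. Phys.} 121, 1989.

\bibitem[BLM87]{BLM87} J.~Bricmont, J.~L. Lebowitz, and C.~Maes.
Percolation in strongly correlated systems: the massless Gaussian field.
\emph{J. Stat. Phys.} 48, 1987.

\bibitem[CD24]{CD24} Z.~Cai and J.~Ding.
Incipient infinite clusters and volume growth for Gaussian free fields
and loop soups on metric graphs. Preprint, 2024.

\bibitem[CD25]{CD25} Z.~Cai and J.~Ding.
One-arm exponent of critical level-set for metric graph Gaussian free
field in high dimensions. \emph{Probab. Theory Related Fields} 191, 2025.

\bibitem[CDPR24]{CDPR24} C.~Chalhoub, A.~Drewitz, A.~Pr\'evost, and
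P.-F. Rodriguez. Universality classes for percolation models with
long-range correlations. Preprint, 2024.

\bibitem[DGRS23]{DGRS23} H.~Duminil-Copin, S.~Goswami, P.-F. Rodriguez,
and F.~Severo. Equality of critical parameters for percolation of
Gaussian free field level sets. \emph{Duke Math. J.} 172, 2023.

\bibitem[DGRST23]{DGRST23} H.~Duminil-Copin, S.~Goswami, P.-F. Rodriguez,
F.~Severo, and A.~Teixeira. Phase transition for the vacant set of random
walk and random interlacements. Preprint, 2023.

\bibitem[DM23]{DM23} V.~Dewan and S.~Muirhead.
Upper bounds on the one-arm exponent for dependent percolation models.
\emph{Probab. Theory Related Fields} 185, 2023.

\bibitem[DPR23]{DPR23} A.~Drewitz, A.~Pr\'evost, and P.-F. Rodriguez.
Critical exponents for a percolation model on transient graphs.
\emph{Invent. Math.} 232, 2023.

\bibitem[DPR24]{DPR24} A.~Drewitz, A.~Pr\'evost, and P.-F. Rodriguez.
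Cluster volumes for the Gaussian free field on metric graphs.
Preprint, 2024.

\bibitem[Fen26]{Fen26} Y.~Feng.
Polynomial decay of the one-arm probability for critical percolation in
dimensions three and higher. arXiv:2612.24674, 2026.

\bibitem[Gao26]{Gao26} Y.~Gao.
Critical one-arm probabilities for metric-graph loop soups in dimensions
\(d\ge3\). arXiv:2611.06298, 2026.

\bibitem[Hut21]{Hut21} T.~Hutchcroft.
Power-law bounds for critical long-range percolation below the
upper-critical dimension. \emph{Probab. Theory Related Fields} 181, 2021.

\bibitem[Hut22a]{Hut22} T.~Hutchcroft.
Sharp hierarchical upper bounds on the critical two-point function for
long-range percolation on \(\Z^d\). \emph{J. Math. Phys.} 63, 2022.

\bibitem[Hut22b]{Hut22b} T.~Hutchcroft.
On the derivation of mean-field percolation critical exponents from the
triangle condition. \emph{J. Stat. Phys.} 189, 2022.

\bibitem[Hut25]{Hut25} T.~Hutchcroft.
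Critical long-range percolation I, II, III. Preprints, 2025.

\bibitem[KN24]{KN24} G.~Kozma and S.~Nitzan.
A reduction of the \(\theta(p_c)=0\) problem to a conjectured inequality.
Preprint, 2024.

\bibitem[Lup16]{Lup16} T.~Lupu.
From loop clusters and random interlacements to the free field.
\emph{Ann. Probab.} 44, 2016.

\bibitem[M\"on24]{Mon24} C.~M\"onch.
Inhomogeneous long-range percolation in the weak decay regime.
\emph{Probab. Theory Related Fields} 189, 2024.

\bibitem[RS13]{RS13} P.-F. Rodriguez and A.-S. Sznitman.
Phase transition and level-set percolation for the Gaussian free field.
\emph{Comm. Math. Phys.} 320, 2013.

\bibitem[Sak73]{Sak73} J.~Sak.
Recursion relations and fixed points for ferromagnets with long-range
interactions. \emph{Phys. Rev. B} 8, 1973.

\bibitem[SS09]{SS09} V.~Sidoravicius and A.-S. Sznitman.
Percolation for the vacant set of random interlacements.
\emph{Comm. Pure Appl. Math.} 62, 2009.

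\bibitem[Szn10]{Szn10} A.-S. Sznitman.
Vacant set of random interlacements and percolation.
\emph{Ann. of Math.} 171, 2010.

\bibitem[Szn12]{Szn12} A.-S. Sznitman.
An isomorphism theorem for random interlacements.
\emph{Electron. Commun. Probab.} 17, 2012.

\bibitem[Wei84]{Wei84} A.~Weinrib.
Long-range correlated percolation. \emph{Phys. Rev. B} 29, 1984.

\end{thebibliography}
\endgroup
\end{document}
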